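\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\bX}{\mathbb X}
\newcommand{\bY}{\mathbb Y}
\newcommand{\dd}{\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}

\title{An optimal rearrangement form of Korn's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two inequalities between the decreasing rearrangements of the symmetric and the skew part of a gradient. They hold in every dimension, and we show by means of laminates that they are optimal for every step profile. They determine the best constant in Korn's inequality, and in its trace-free version, in all $2$-convex and all $2$-concave rearrangement-invariant spaces. This constant does not depend on the dimension, and in $L^p$ it is $p^*-1$. The first inequality also holds for fields that are only tangent to the boundary of a convex polytope. There it gives the sharp constant $p-1$ for $p\ge2$, while for $p<2$ no constant works for all convex polygons.
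\end{abstract}
\maketitle

\section{Introduction}

Let $u$ be a vector field on $\R^d$, $d\ge2$. Write $\cE(u)$ and $\cA(u)$ for the symmetric and the skew part of $\nabla u$, and set
\[
\cE_0(u)=\cE(u)-\frac{\dv u}{d}\,\Id,\qquad
\cA_0(u)=\cA(u)+\frac{\dv u}{d}\,\Id .
\]
For $1<p<\infty$ and $u\in C_c^\infty(\R^d,\R^d)$, Korn's inequality and its trace-free version read
\[
\|\cA(u)\|_{L^p}\le C(p,d)\|\cE(u)\|_{L^p},\qquad
\|\cA_0(u)\|_{L^p}\le C_0(p,d)\|\cE_0(u)\|_{L^p},
\]
where matrices carry the Frobenius norm and the constants are the best possible. Put $p^*=\max(p,p/(p-1))$. Cassese~\cite{Cas} proved that both constants lie between $p^*-1$ and $\sqrt3\,(p^*-1)$ and that $C(p,2)\le1.158(p^*-1)$. He conjectured that the lower bound is the true value. He also estimated the constants in Orlicz spaces, up to a universal factor, and compared them with constants for martingales.

The planar $L^p$ problem has since been solved. Guerra~\cite{Gue} found the norm of the Beurling--Ahlfors transform on real functions, which gives $C(p,2)$ by the reduction in~\cite{Cas}. Agazzi et al.~\cite{Ag} proved the Iwaniec conjecture, which gives $C_0(p,2)$. Domelevo and Petermichl~\cite{DP} then computed the corresponding Bellman function.

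This paper treats a finer question, in all dimensions: how does the distribution of $|\cE(u)|$ restrict that of $|\cA(u)|$? Let $F^*$ denote the decreasing rearrangement of $|F|$, a function on $(0,\infty)$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $u\in C_c^\infty(\R^d,\R^d)$, and let $(f,g)$ be either $(\cE(u)^*,\cA(u)^*)$ or $(\cE_0(u)^*,\cA_0(u)^*)$. Then, for every $s>0$,
\begin{align}
\int_0^s g^2&\le\int_0^s f^2+\frac1s\Big(\int_0^s g\Big)^2,\tag{I}\label{I}\\
\int_s^\infty g^2&\le\int_s^\infty f^2+\frac1s\Big(\int_0^s f\Big)^2.\tag{II}\label{II}
\end{align}
\end{theorem}

Inequality \eqref{I} says that the variance of $g$ on $(0,s)$ is at most the mean of $f^2$ on $(0,s)$.

The theorem has a converse. By a \emph{profile} we mean a bounded nonincreasing function $h\ge0$ on $(0,\infty)$ that vanishes for large $s$. A \emph{step profile} takes finitely many values. For profiles, $h_k\to h$ will mean that the supports are uniformly bounded, $h_k\to h$ almost everywhere, and $h_k(0+)\to h(0+)$.

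\begin{theorem}\label{thm:converse}
Let $d\ge2$ and let $f,g$ be step profiles.
\begin{enumerate}
\item[(a)] If \eqref{I} holds for all $s$, there are a step profile $\tilde f$ with $\int_0^s\tilde f^2\le\int_0^sf^2$ for all $s$, and fields $u_k\in C_c^\infty(\R^d,\R^d)$, such that $\cE(u_k)^*\to\tilde f$ and $\cA(u_k)^*\to g$.
\item[(b)] If \eqref{II} holds for all $s$, there are a step profile $\tilde g$ with $\int_s^\infty\tilde g^2\ge\int_s^\infty g^2$ for all $s$, and fields $u_k\in C_c^\infty(\R^d,\R^d)$, such that $\cE(u_k)^*\to f$ and $\cA(u_k)^*\to\tilde g$.
\end{enumerate}
In both cases $\cE_0(u_k)^*$ and $\cA_0(u_k)^*$ have the same limits as $\cE(u_k)^*$ and $\cA(u_k)^*$.
\end{theorem}

Thus \eqref{I} is the only relation between $\cA(u)^*$ and the function $s\mapsto\int_0^s(\cE(u)^*)^2$. Likewise \eqref{II} is the only relation between $\cE(u)^*$ and $s\mapsto\int_s^\infty(\cA(u)^*)^2$.

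This reduces the computation of best constants to a problem on the half-line. Let $\bX,\bY$ be rearrangement-invariant Banach function spaces on $(0,\infty)$. Let $C(\bX,\bY,d)$ be the best constant in
\[
\|\cA(u)^*\|_{\bX}\le C\|\cE(u)^*\|_{\bY},\qquad u\in C_c^\infty(\R^d,\R^d),
\]
and let $C_0(\bX,\bY,d)$ be its trace-free analogue.

\begin{theorem}\label{thm:ri}
If $\bY$ is $2$-convex and $\bX$ is arbitrary, then for every $d\ge2$
\[
C(\bX,\bY,d)=C_0(\bX,\bY,d)=\sup\frac{\|g\|_{\bX}}{\|f\|_{\bY}},
\]
where the supremum is over step profiles $f\ne0$ and $g$ that satisfy \eqref{I}. If $\bX$ is $2$-concave and $\bY$ is arbitrary, the same formula holds with \eqref{II} in place of \eqref{I}.
\end{theorem}

The supremum can be bounded explicitly, with no loss for power functions.

\begin{corollary}\label{cor:orlicz}
Let $c\ge1$ and let $\Phi$ be a Young function that is $C^2$ on $(0,\infty)$, with $\Phi'>0$ there. Suppose that $t\Phi''(t)/\Phi'(t)$ takes its values in $[1,c]$, or that it takes its values in $[1/c,1]$. Then, for all $d\ge2$ and $u\in C_c^\infty(\R^d,\R^d)$,
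\[
\int\Phi(|\cA(u)|)\le\int\Phi(c|\cE(u)|),\qquad
\int\Phi(|\cA_0(u)|)\le\int\Phi(c|\cE_0(u)|).
\]
In particular $C(p,d)=C_0(p,d)=p^*-1$ for all $1<p<\infty$ and $d\ge2$.
\end{corollary}

Finally, we weaken the boundary condition. For fields tangent to the boundary, the optimal $L^2$ constant was studied by Lewicka and M\"uller~\cite{LM}. Bauer and Pauly~\cite{BP} showed that on polyhedra it is the same as in the whole space. In $L^p$ the answer depends on the side of $2$ on which $p$ lies.

\begin{theorem}\label{thm:polytope}
Let $P\subset\R^d$ be the interior of a bounded convex polytope, with outer normal $n$. Then \eqref{I} holds, for both choices of $(f,g)$, for every $u\in W^{1,2}(P,\R^d)$ with $u\cdot n=0$ on $\partial P$. For such fields and $2\le p<\infty$,
\[
\|\cA(u)\|_{L^p(P)}\le(p-1)\|\cE(u)\|_{L^p(P)},\qquad
\|\cA_0(u)\|_{L^p(P)}\le(p-1)\|\cE_0(u)\|_{L^p(P)},
\]
and $p-1$ is the best constant for each $P$. If $1<p<2$, the best constant for tangent $W^{1,p}$ fields on the regular $N$-gon tends to infinity with $N$.
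\end{theorem}

The upper bounds start from the Br\'ezis--Strauss decomposition~\cite{BS}. Its use for dimension-free bounds on singular integrals goes back to Ouyang, Spector and Stockdale. It is developed by Ba\~nuelos, Hormozi and Volberg~\cite{BHV}, who also point out its role in the Iwaniec problem. We use it to prove integral inequalities for a function of Burkholder~\cite{Bur} and \v Sver\'ak~\cite{Sve}; in the plane these follow from~\cite{Ag}. The value $p^*-1$ alone could be obtained from them by the integration over scales of Baernstein and Montgomery-Smith~\cite{BM}. The new steps are the passage to \eqref{I} and \eqref{II}, the converse theorem, and the treatment of polytopes. We do not determine Korn's constant in spaces that are neither $2$-convex nor $2$-concave; see Section~\ref{sec:end}.

\subsection{Preliminaries}
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $L^2$ inner product and norm. Rearrangements of functions on a space of finite measure are extended by zero. For a nonincreasing $h\ge0$ in $L^1\cap L^2(0,\infty)$ put
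\[
\bar h(s)=\frac1s\int_0^sh,\qquad
V_h(s)=\int_0^sh^2-s\bar h(s)^2=\int_0^s\big(h(r)-\bar h(s)\big)^2\,\dd r .
\]
Then $V_h(0+)=0$, $V_h(\infty)=\|h\|^2$ and $V_h'=(\bar h-h)^2$. Hence \eqref{I} and \eqref{II} are respectively equivalent to
\begin{equation}\label{eq:osc}
\int_0^s(\bar g-g)^2\le\int_0^sf^2
\qquad\text{and}\qquad
\int_s^\infty g^2\le\int_s^\infty(\bar f-f)^2 .
\end{equation}
The quantity $\bar h-h$ is the oscillation of Bennett, DeVore and Sharpley~\cite{BDS}.

For rearrangement-invariant spaces we follow~\cite{BSh}. A space is \emph{$2$-convex} if its norm satisfies $\|(h_1^2+h_2^2)^{1/2}\|_{\bX}^2\le\|h_1\|_{\bX}^2+\|h_2\|_{\bX}^2$, and \emph{$2$-concave} if the reverse inequality holds. The Orlicz space $L^\Phi$ is $2$-convex if $\Phi(\sqrt t)$ is convex, and $2$-concave if $\Phi(\sqrt t)$ is concave.

\section{The setup}

Let $\T$ be a flat $d$-dimensional torus and let $E_1,E_2$ be Euclidean spaces. We call $T\colon L^2(\T,E_1)\to L^2(\T,E_2)$ a \emph{second-order contraction} if it annihilates constants and is the Fourier multiplier $m(\xi/|\xi|)$, where
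\[
m(\theta)=\sum_{j,k}m_{jk}\theta_j\theta_k,\qquad m_{jk}\in\mathcal L(E_1,E_2),
\]
has operator norm at most $1$ for $|\theta|=1$. Such a $T$ is a contraction on $L^2$, its adjoint $T^\dagger$ is of the same kind, and
\begin{equation}\label{eq:local}
T\Delta v=\sum_{j,k}m_{jk}\partial_j\partial_kv,\qquad v\in W^{2,2}(\T,E_1).
\end{equation}
The two symbols below appear in~\cite[Section 2]{Cas}.

\begin{proposition}\label{prop:symbol}
There are second-order contractions $T$ and $T_0$ such that $\cA(u)=T\cE(u)$ and $\cA_0(u)=T_0\cE_0(u)$ for all $u\in C^\infty(\T,\R^d)$.
\end{proposition}

\begin{proof}
For $S$ symmetric, respectively symmetric and trace-free, set
\[
m(\theta)S=S\theta\otimes\theta-\theta\otimes S\theta,\qquad
m_0(\theta)S=m(\theta)S+\frac{S\theta\cdot\theta}{d-1}\,\Id .
\]
The Fourier coefficients of $\nabla u$ have the form $a\otimes\theta$. If $S$ is the symmetric part of $a\otimes\theta$, then $2S\theta=a+(a\cdot\theta)\theta$, so $m(\theta)S$ is the skew part. The trace-free part $S_0$ of $S$ satisfies $m(\theta)S_0=m(\theta)S$ and $S_0\theta\cdot\theta=\frac{d-1}{d}\,a\cdot\theta$. This proves both identities.

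To bound the symbols, rotate so that $\theta=e_1$. Then $|m(\theta)S|^2=2\sum_{j\ge2}S_{1j}^2\le|S|^2$. If $S$ is trace-free, then $\sum_{j\ge2}S_{jj}^2\ge S_{11}^2/(d-1)$, and therefore
\[
|m_0(\theta)S|^2=2\sum_{j\ge2}S_{1j}^2+\frac{d}{(d-1)^2}S_{11}^2
\le2\sum_{j\ge2}S_{1j}^2+\frac{d}{d-1}S_{11}^2\le|S|^2.\qedhere
\]
\end{proof}

\section{The toolkit: an obstacle problem and Burkholder's function}

\subsection{The obstacle problem}
We need the following form of the decomposition in~\cite{BS,BHV}. Let $Q$ be a flat torus or a bounded convex domain, and let $E$ be a Euclidean space. Let $W\subset W^{1,2}(Q,E)$ be a closed subspace that contains $C_c^\infty(Q,E)$ and is preserved by the maps $v\mapsto v/\sqrt{\varepsilon^2+|v|^2}$.

\begin{lemma}\label{lem:obstacle}
Let $t>0$, and let $H\in L^2(Q,E)$ be orthogonal to the constants that belong to $W$. Then $H=\mu+w$, and there is $v\in W\cap W^{2,2}_{\mathrm{loc}}$ with
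\begin{equation}\label{eq:EL}
\langle\nabla v,\nabla\varphi\rangle=\langle w,\varphi\rangle\qquad\text{for all }\varphi\in W,
\end{equation}
such that the following hold for $\Omega=\{v\ne0\}$:
\begin{enumerate}
\item[(i)] $|\mu|\le t$ a.e., and $|\mu|=t$ a.e.\ in $\Omega$;
\item[(ii)] $\nabla^2v=0$ and $w=0$ a.e.\ outside $\Omega$;
\item[(iii)] $\langle w,\mu\rangle\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Poincar\'e's inequality, $|\langle H,v\rangle|\le C\|\nabla v\|$ on $W$. The convex continuous functional
\[
\tfrac12\|\nabla v\|^2+t\|v\|_{L^1}-\langle H,v\rangle
\]
is therefore coercive on $W$ and has a minimiser $v$. The optimality condition is \eqref{eq:EL} with $w=H-\mu$, for some $\mu$ in the subdifferential of $t\|\cdot\|_{L^1}$ at $v$. This means that $|\mu|\le t$ and that $\mu=tv/|v|$ in $\Omega$, which gives (i).

Since $-\Delta v=w\in L^2$, we have $v\in W^{2,2}_{\mathrm{loc}}$. The gradient of a Sobolev function vanishes a.e.\ on its zero set, and two applications of this fact give (ii). Finally, $\varphi=v/\sqrt{\varepsilon^2+|v|^2}$ satisfies $\nabla v\cdot\nabla\varphi\ge0$ pointwise. Inserting it in \eqref{eq:EL} and letting $\varepsilon\to0$ gives (iii).
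\end{proof}

\subsection{From Burkholder's function to rearrangements}
For $t,x,y\ge0$ let
\[
M_t(x,y)=\big(x^2-(y-t)^2\big)\mathbf 1_{\{x+y>t\}}
=\big(x^2-(t-y)_+^2\big)_+-(y-t)_+^2 .
\]
Up to the term $x^2-y^2$, this is the function of~\cite{Bur,Sve}; in this form it is used in~\cite{DP}. The second expression shows that
\begin{gather}
M_t(x,y)\ge x^2-(y-t)^2,\qquad M_t(x,y)\ge0\ \text{ if }y\le t,\label{eq:Mlower}\\
M_t(x,y)\le(x^2-\beta^2)_++M_t(\beta,y)\qquad\text{for all }\beta\ge0.\label{eq:Mupper}
\end{gather}

\begin{lemma}\label{lem:rearr}
\leavevmode
\begin{enumerate}
\item[(a)] Let $F,G$ be square integrable on a space of finite measure, and let $\kappa\ge0$. If $\int M_t(|F|,|G|)\ge-\kappa$ for all $t>0$, then $V_{G^*}(s)\le\kappa+\int_0^s(F^*)^2$ for all $s>0$.
\item[(b)] If profiles $f,g$ satisfy \eqref{I} for all $s$, then $\int_0^\infty M_t(f,g)\ge0$ for all $t\ge0$.
\end{enumerate}
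\end{lemma}

\begin{proof}
(a) Write $f=F^*$ and $g=G^*$. Fix $\beta>0$ and set $\alpha=\kappa+\int_0^\infty(f^2-\beta^2)_+$. If $t\ge\beta$, then $M_t(\beta,0)=0$, so \eqref{eq:Mupper} and equimeasurability give
\begin{equation}\label{eq:beta}
\alpha+\int_0^\infty M_t(\beta,g)\ge0 .
\end{equation}

We claim that $\ell(s)=\alpha+\beta^2s-V_g(s)$ is nonnegative. It is continuous, $\ell(0)\ge0$, and $\ell(s)\to\infty$ as $s\to\infty$. So it suffices to consider a minimum point $s_1>0$. Let $t=\bar g(s_1)$. The one-sided derivatives of $\ell$ at $s_1$ are $\beta^2-(t-g(s_1\pm))^2$, and minimality gives
\[
t-g(s_1+)\le\beta\le t-g(s_1-).
\]
Since $g$ is nonincreasing, both inequalities are equalities. Hence $t\ge\beta$, and $g\ge t-\beta$ on $(0,s_1)$ while $g\le t-\beta$ on $(s_1,\infty)$. Consequently
\[
\int_0^\infty M_t(\beta,g)=\int_0^{s_1}\big(\beta^2-(g-t)^2\big)=\beta^2s_1-V_g(s_1),
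\]
and \eqref{eq:beta} says that $\ell(s_1)\ge0$. This proves the claim.

Now fix $s$ and let $\beta\downarrow f(s)$. Then $\alpha+\beta^2s\to\kappa+\int_0^sf^2$, and (a) follows.

(b) By continuity we may assume $t>0$. If $t\ge g(0+)$, the integrand is nonnegative. Otherwise choose $s$ with $\bar g(s)=t$. Then $g\le t$ on $(s,\infty)$, and \eqref{eq:Mlower} gives $\int_0^\infty M_t(f,g)\ge\int_0^sf^2-V_g(s)\ge0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\begin{proposition}\label{prop:M}
Let $T$ be a second-order contraction, let $F\in L^2(\T,E_1)$ have mean zero, and let $G=TF$. Then, for all $t>0$,
\[
\int M_t(|F|,|G|)\ge0,\qquad \int M_t(|G|,|F|)\ge\|G\|^2-\|F\|^2 .
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:obstacle} with $W=W^{1,2}(\T,E_2)$ and $H=G$. By \eqref{eq:local} and (ii), the field $S=T^\dagger w$ satisfies
\begin{equation}\label{eq:S}
S=0\ \text{ outside }\Omega,\qquad\|S\|\le\|w\|,\qquad\langle w,G\rangle=\langle S,F\rangle .
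\end{equation}
By (iii), $\|w\|^2\le\langle w,G\rangle\le\|w\|\,\|\mathbf 1_\Omega F\|$. In $\Omega$ we have $|w|\ge\big||G|-t\big|$, and outside $\Omega$ we have $|G|\le t$. So \eqref{eq:Mlower} gives
\[
\int M_t(|F|,|G|)\ge\int_\Omega\big(|F|^2-(|G|-t)^2\big)\ge\|\mathbf 1_\Omega F\|^2-\|w\|^2\ge0 .
\]

For the second inequality apply the lemma to $H=F$ instead. Outside the new set $\Omega$ we have $\mu=F$, and $T\mu=G$ by \eqref{eq:local}. Also (iii) gives $t^2|\Omega|\le\int_\Omega F\cdot\mu\le t\int_\Omega|F|$. Therefore
\[
\int_{\Omega^c}|G|^2\le\|\mu\|^2=\int_{\Omega^c}|F|^2+t^2|\Omega|
\le\int_{\Omega^c}|F|^2+\int_\Omega(2t|F|-t^2).
\]
Together with \eqref{eq:Mlower}, this yields
\[
\int M_t(|G|,|F|)\ge\int_\Omega\big(|G|^2-|F|^2+2t|F|-t^2\big)\ge\|G\|^2-\|F\|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Regard $u$ as a field on a large torus. Let $(F,G)$ be $(\cE(u),\cA(u))$ or $(\cE_0(u),\cA_0(u))$. By Proposition~\ref{prop:symbol}, Proposition~\ref{prop:M} applies to this pair. Its first inequality and Lemma~\ref{lem:rearr}(a) give \eqref{I}. Its second inequality and the same lemma, with $F$ and $G$ exchanged and $\kappa=\|f\|^2-\|g\|^2\ge0$, give
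\[
\int_0^sf^2-s\bar f(s)^2\le\|f\|^2-\|g\|^2+\int_0^sg^2 .
\]
This is \eqref{II}.
\end{proof}

\begin{remark}
The proof gives \eqref{I} and \eqref{II} for every second-order contraction, for instance for the Beurling--Ahlfors transform on the torus.
\end{remark}

\section{Laminates and sharpness}\label{sec:lam}

\subsection{Zigzag martingales}
A \emph{zigzag martingale} is a bounded martingale $(X_k,Y_k)$ in $\R^2$, started at the origin, in which each step splits the current position into at most two points along a line of slope $\pm1$. Note that $\mathbb EX_\infty^2=\mathbb EY_\infty^2$. As in~\cite{Cas}, the law of
\[
\frac{X_k}{\sqrt2}(e_1\otimes e_2+e_2\otimes e_1)+\frac{Y_k}{\sqrt2}(e_1\otimes e_2-e_2\otimes e_1)
\]
is a laminate of finite order with barycentre $0$. These matrices are trace-free, and their symmetric and skew parts have norms $|X_k|$ and $|Y_k|$.

Call a measure on $[0,\infty)^2$ \emph{attainable} if it is a finite sum of positive multiples of laws of $(|X_\infty|,|Y_\infty|)$ for zigzag martingales. This class is preserved by exchanging the two coordinates.

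\begin{lemma}\label{lem:realise}
Let $\nu$ be attainable, and let $f,g$ be the decreasing rearrangements of the two coordinates with respect to $\nu$. Then there are $u_k\in C_c^\infty(\R^d,\R^d)$ such that $\cE(u_k)^*,\cE_0(u_k)^*\to f$ and $\cA(u_k)^*,\cA_0(u_k)^*\to g$.
\end{lemma}

\begin{proof}
We use the following standard result~\cite[Lemma 3.2]{MS}. Let $\sum\lambda_j\delta_{A_j}$ be a laminate of finite order with barycentre $0$, let $B$ be a ball and let $\varepsilon>0$ be small. Then there is a Lipschitz map $u$ vanishing on $\partial B$ such that $|\{x\in B:|\nabla u-A_j|<\varepsilon\}|=\lambda_j|B|$ for all $j$.

Assign to each summand of $\nu$ a ball whose volume is its mass, with disjoint closures. Apply the result there to the martingale stopped at time $k$, with $\varepsilon\le1/k$. Extend by zero and mollify at a sufficiently small scale. The distributions then converge weakly, so the rearrangements converge almost everywhere. By the martingale property, $|X_k|\le f(0+)$ and $|Y_k|\le g(0+)$. These are convex constraints, so they survive mollification up to an error $1/k$, and the suprema converge as well.
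\end{proof}

It is convenient to record a position $(X,Y)$ as the unordered pair $\{a,b\}=\{Y-X,Y+X\}$. A step keeps one entry fixed and splits the other with the correct mean. Exchanging the entries, or changing the sign of both, is a symmetry that preserves $(|X|,|Y|)$. Put
\[
q_{\{a,b\}}(t)=(b-t)(t-a)=X^2-(Y-t)^2 .
\]
Each step preserves the mean of this polynomial. Conversely, an identity
\begin{equation}\label{eq:step}
c\,q_{\{a,b\}}=c'q_{\{a',b\}}+c''q_{\{a'',b\}},\qquad c',c''>0,
\end{equation}
means that $c=c'+c''$ and $ca=c'a'+c''a''$. It therefore describes a step which divides a mass $c$ at $\{a,b\}$ into the masses $c'$ and $c''$.

\subsection{The construction}
The next proposition is the heart of Theorem~\ref{thm:converse}. When the first coordinate is constant, it is close to the link between martingale transforms of bounded variables and BMO found by Stolyarov, Vasyunin and Zatitskii~\cite{SVZ}. The cycle in its proof is a variant of Tartar's square~\cite{Tar}.

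\begin{proposition}\label{prop:ladder}
Let $(x_i,y_i)$, $1\le i\le n$, be distinct points of $[0,\infty)^2\setminus\{0\}$, with $x_i$ and $y_i$ both nondecreasing in $i$. Let $\nu=\sum m_i\delta_{(x_i,y_i)}$, $m_i\ge0$, satisfy $\int M_t\,\dd\nu\ge0$ for all $t\ge0$. Then there is a finitely supported attainable measure $\tilde\nu$ which has the same $y$-marginal as $\nu$ on $(0,\infty)$ and satisfies
\[
\int(x^2-\lambda)_+\,\dd\tilde\nu\le\int(x^2-\lambda)_+\,\dd\nu\qquad\text{for all }\lambda\ge0 .
\]
\end{proposition}

\begin{proof}
Let $a_i=y_i-x_i$, $b_i=y_i+x_i$ and $b_0=0$, so that $b_0<b_1<\dots<b_n$. Set
\[
q_i=q_{\{a_i,b_i\}},\qquad P_i=\sum_{j\ge i}m_jq_j,\qquad c_i=\sum_{j\ge i}m_j .
\]
The function $\phi(t)=\int M_t\,\dd\nu$ equals the concave polynomial $P_i$ on $[b_{i-1},b_i]$ and vanishes for $t\ge b_n$.

\emph{Step 1: extreme rays.} The admissible vectors $(m_i)$ form the polyhedral cone defined by $m_i\ge0$ and $\phi(b_j)\ge0$, $0\le j\le n-1$. The conclusion is additive in $\nu$, so we may assume that $(m_i)$ spans an extreme ray. Discarding points of zero mass, we may also assume that all $m_i>0$. Then $n-1$ linearly independent constraints among the $\phi(b_j)\ge0$ are equalities. The last constraint is
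\[
\phi(b_{n-1})=m_n(b_n-b_{n-1})(b_{n-1}-a_n)\ge0,
\]
which is either strict or identically satisfied with equality. It follows that
\begin{equation}\label{eq:tight}
a_n\le b_{n-1},\qquad\phi(b_j)=0\quad\text{for }0\le j\le n-2 .
\end{equation}
If $n=1$, this says $y_1\le x_1$, and $\tilde\nu=m_1\delta_{(y_1,y_1)}$ is attained in one step. Assume from now on that $n\ge2$.

\emph{Step 2: the lower points.} For $1\le i\le n-2$, the polynomial $P_i$ vanishes at $b_{i-1}$ and $b_i$, so $P_i=c_iq_{\{b_{i-1},b_i\}}$. For $i\le n-3$, the identity $P_i=m_iq_i+P_{i+1}$ thus has the form \eqref{eq:step}, with fixed entry $b_i$.

Suppose $n\ge3$ and start with mass $c_1$ at the origin. One step takes it to $\{0,\pm b_1\}$, and these two positions are equivalent by symmetry. The steps just found then leave mass $m_i$ at $\{a_i,b_i\}$ for each $i\le n-3$, and bring the remaining mass $c_{n-2}$ to $\{b_{n-3},b_{n-2}\}$.

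To treat the top points, write
\[
\sigma=b_{n-2},\qquad(a,b)=(a_{n-1},b_{n-1}),\qquad(a',b')=(a_n,b_n).
\]
Then $\sigma<b<b'$, and the equation $P_{n-1}(\sigma)=0$ reads
\[
m_{n-1}(b-\sigma)(\sigma-a)+m_n(b'-\sigma)(\sigma-a')=0 .
\]
Hence $a=a'=\sigma$, or $a'<\sigma<a$, or $a<\sigma<a'$.

\emph{Step 3: the case $a=a'=\sigma$.} Here $P_{n-1}=c_{n-1}q_{\{\sigma,b''\}}$, where $b''$ is the weighted mean of $b$ and $b'$. If $n\ge3$, the identity $P_{n-2}=m_{n-2}q_{n-2}+P_{n-1}$ is a further step of the form \eqref{eq:step}. If $n=2$, we go from the origin to $\{0,\pm b''\}$. In both cases a last step splits $b''$ into $b$ and $b'$. Thus $\nu$ itself is attainable.

\emph{Step 4: the case $a'<\sigma<a$.} Now $x_n-x_{n-1}>y_n-y_{n-1}\ge0$. Increase $x_{n-1}$ and decrease $x_n$, keeping $m_{n-1}x_{n-1}^2+m_nx_n^2$ fixed, until $x_n-x_{n-1}=y_n-y_{n-1}$. The resulting measure $\tilde\nu$ has the same $y$-marginal, and by convexity $\int(x^2-\lambda)_+$ has not increased. The polynomials $P_i$, $i\le n-1$, are unchanged. The new points satisfy $\sigma<b\le b'$ and $a=a'$, so $P_{n-1}(\sigma)=0$ forces $a=a'=\sigma$. Step 3 shows that $\tilde\nu$ is attainable.

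\emph{Step 5: the case $a<\sigma<a'$.} Suppose first that $n\ge3$. The strictly concave polynomial $P_{n-1}$ vanishes at $\sigma$ and is nonnegative at $b$, so it is negative at $b_{n-3}$. Since $P_{n-2}(b_{n-3})=0$, we get $q_{n-2}(b_{n-3})>0$, that is, $a_{n-2}<b_{n-3}$. We may therefore split $\{b_{n-3},\sigma\}$ into $\{a_{n-2},\sigma\}$, where we stop, and $\{b,\sigma\}$. From there we repeat the cycle
\begin{align*}
\{\sigma,b\}&\longrightarrow\{a',b\},&&\text{or stop at }\{a,b\},\\
\{a',b\}&\longrightarrow\{a',\sigma\},&&\text{or stop at }\{a',b'\},\\
\{a',\sigma\}&\longrightarrow\{b,\sigma\},&&\text{or stop at }\{a_{n-2},\sigma\}.
\end{align*}
These steps are legitimate because $a<\sigma<a'$, $\sigma<b<b'$ and $a_{n-2}<a'\le b$. Each round stops with a fixed positive probability. So all the mass ends at the three top points, with masses $m_j'$ such that $\sum_{j\ge n-2}m'_jq_j=P_{n-2}$.

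To conclude that $m_j'=m_j$, we check that $q_{n-2},q_{n-1},q_n$ are linearly independent. Suppose $\gamma_1q_{n-2}+\gamma_2q_{n-1}+\gamma_3q_n=0$ with $\gamma_3\ge0$. At $t=\sigma$ we have $q_{n-2}=0$ and $q_{n-1}>0>q_n$, so $\gamma_2\ge0$. At $t=b$ we have $q_{n-2}<0$, $q_{n-1}=0$ and $q_n\ge0$, so $\gamma_1\ge0$. The leading coefficient gives $\gamma_1+\gamma_2+\gamma_3=0$, so all three vanish.

If $n=2$, then $\sigma=0$. We go from the origin to $\{0,\pm b\}$ and run the same cycle, except that the third step splits $a'$ into $\pm b$ and never stops. The total mass and the mean of $q(0)$ are preserved, also under the change of sign. As $q_1(0)>0>q_2(0)$, these two quantities determine the final masses, which are therefore $m_1$ and $m_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
(a) Let $\nu$ be the image under $(f,g)$ of Lebesgue measure on $\{f+g>0\}$. By Lemma~\ref{lem:rearr}(b), Proposition~\ref{prop:ladder} applies to $\nu$. The rearrangements of the coordinates with respect to $\tilde\nu$ are a step profile $\tilde f$ and $g$. Since $\int_0^sh^2=\min_{\lambda\ge0}\big(\lambda s+\int(h^2-\lambda)_+\big)$ for every profile $h$, we have $\int_0^s\tilde f^2\le\int_0^sf^2$. Lemma~\ref{lem:realise} provides the fields.

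(b) Letting $s\to0$ in \eqref{II} gives $\|g\|\le\|f\|$. Choose $\delta>0$ such that $f$ and $g$ are constant on $(0,\delta)$. Raise $g$ on this interval to obtain a step profile $g_1$ with $\|g_1\|=\|f\|$. Then $V_f(s)\le\int_0^sg_1^2$ for all $s$. Indeed, for $s\ge\delta$ this is a restatement of \eqref{II}, and for $s<\delta$ we have $V_f(s)=0$.

So the pair $(g_1,f)$ satisfies \eqref{I}. Apply the construction of (a) to it and exchange the coordinates. We get an attainable measure with rearrangements $f$ and $\tilde g$, where $\int_0^s\tilde g^2\le\int_0^sg_1^2$. Attainability implies $\|\tilde g\|=\|f\|=\|g_1\|$. Hence $\int_s^\infty\tilde g^2\ge\int_s^\infty g_1^2\ge\int_s^\infty g^2$, and Lemma~\ref{lem:realise} completes the proof.
\end{proof}

\section{Best constants in function spaces}

\subsection{Rearrangement-invariant spaces}

\begin{proof}[Proof of Theorem~\ref{thm:ri}]
We first note that $h_k\to h$ implies $\|h_k\|_{\bX}\to\|h\|_{\bX}$. The lower bound is the Fatou property. For the upper bound, let $[0,L]$ contain all the supports and fix $\varepsilon>0$. By monotonicity, for large $k$,
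\[
h_k(s)\le h\big(s/(1+\varepsilon)\big)+\varepsilon\mathbf 1_{(0,L)}(s),
\]
and the dilation by $1+\varepsilon$ has norm at most $1+\varepsilon$ on $\bX$.

\emph{Upper bounds.} Let $(f,g)$ be as in Theorem~\ref{thm:main}, with $f\ne0$ and both supported in $[0,L]$. It is enough to approximate $(f,g)$ uniformly by step profiles $(f_1,g_1)$ on $[0,L]$ that satisfy the same inequality. For \eqref{II}, any $f_1\ge f$ and $g_1\le g$ will do. For \eqref{I}, take $|g_1-g|\le\varepsilon$. Then
\[
V_{g_1}(s)^{1/2}\le V_g(s)^{1/2}+\varepsilon\min(s,L)^{1/2},\qquad
\int_0^sf^2\ge\frac{\min(s,L)}{L}\|f\|^2 .
\]
So any $f_1\ge(1+\varepsilon\sqrt L/\|f\|)f$ will do.

\emph{Lower bounds.} By Theorem~\ref{thm:converse}, it suffices to show that $\|\tilde f\|_{\bY}\le\|f\|_{\bY}$ in the first case and $\|\tilde g\|_{\bX}\ge\|g\|_{\bX}$ in the second. Averaging the squares over the cells of a fine uniform grid preserves the relations in Theorem~\ref{thm:converse}. By continuity of the norms we may thus assume that all the functions are constant on these cells.

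By the Hardy--Littlewood--P\'olya theorem, $\tilde f^2$ is then at most a convex combination of permutations of $f^2$. Likewise $\tilde g^2$ is at least a convex combination of permutations of $g^2$. The functional $h\mapsto\|h^{1/2}\|_{\bY}^2$ is monotone and convex in the first case, and $h\mapsto\|h^{1/2}\|_{\bX}^2$ is monotone and concave in the second. The claim follows.
\end{proof}

\begin{remark}\label{rem:modular}
Let $\Phi$ be a finite Young function with $\Phi(\sqrt t)$ convex or concave. The same proof applies with modulars in place of norms. It shows that $\int\Phi(|\cA(u)|)\le\int\Phi(C|\cE(u)|)$ holds for all $u$ if and only if $\mathbb E\,\Phi(|Y_\infty|)\le\mathbb E\,\Phi(C|X_\infty|)$ holds for all zigzag martingales. For these $\Phi$ and every $d$, the quasiconvex and rank-one convex constants of~\cite[Section 6.1]{Cas} therefore coincide with the constant for real $\pm1$ martingale transforms.
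\end{remark}

\subsection{Orlicz and Lebesgue spaces}
Corollary~\ref{cor:orlicz} follows from Theorem~\ref{thm:main} and the next proposition. For its last assertion take $\Phi(t)=t^p$ and $c=p^*-1$, and use the lower bounds of~\cite{Cas}. For powers, the proposition is related to the sharp estimates for $\bar h-h$ in~\cite{KS}.

\begin{proposition}\label{prop:orlicz}
Let $f,g\in L^2(0,\infty)$ be nonnegative and nonincreasing, with bounded supports, and let $\Phi$ and $c$ be as in Corollary~\ref{cor:orlicz}. Then $\int\Phi(g)\le\int\Phi(cf)$ in each of the following cases:
\begin{enumerate}
\item[(a)] $1\le t\Phi''/\Phi'\le c$, and \eqref{I} holds for all $s$;
\item[(b)] $1/c\le t\Phi''/\Phi'\le1$, $f$ is bounded, and \eqref{II} holds for all $s$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $f,g\neq0$. Write $\psi=\Phi'$. In both cases we use the inequality
\begin{equation}\label{eq:c}
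(1+1/c)^{c-1}\le e^{1-1/c}\le c .
\end{equation}

(a) Replacing $g$ by $\min(g,R)$ does not increase $V_g$, so we may assume that $g$ is bounded. Put
\[
z=\bar g-g=-s\bar g',\qquad m=\frac{c}{c+1}\,\bar g,\qquad\omega=\frac{\psi(m)}{2m}.
\]
Let $0\le\rho\le1+1/c$. The hypothesis, the mean value theorem and \eqref{eq:c} give
\[
|\psi(\rho m)-\psi(m)|\le\psi(m)|\rho^c-1|\le c^2\psi(m)|\rho-1| .
\]
Since $g\le(1+1/c)m$ and $cz-m=c(m-g)$, it follows that
\begin{align*}
\Phi(g)&\le\Phi(m)+\psi(m)(g-m)+\omega c^2(g-m)^2\\
&=\Phi(m)+\omega(c^2z^2-m^2)+\psi(m)(g-cz).
\end{align*}
All the terms are bounded and are $O(s^{-2})$ at infinity. We have $g-cz=\frac{c+1}c\big(m+(c+1)sm'\big)$, and the hypothesis implies $t\psi(t)\le(c+1)\Phi(t)$. Integration by parts gives
\[
\int\psi(m)(g-cz)=\frac{c+1}{c}\int\big(m\psi(m)-(c+1)\Phi(m)\big)\le0 .
\]
The weight $\omega$ is nonincreasing in $s$, so $\int\omega z^2\le\int\omega f^2$ by \eqref{eq:osc}. Finally, $\Phi(m)+\omega(c^2f^2-m^2)\le\Phi(cf)$ because $\Phi(\sqrt t)$ is convex. These estimates prove (a).

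(b) Now put $z=\bar f-f$, $m=\frac c{c+1}\bar f$ and $\omega=\psi(m)/(2m)$. This time $\Phi(\sqrt t)$ is concave and $\omega$ is nondecreasing in $s$. Hence, by \eqref{eq:osc},
\[
\int\Phi(g)\le\int\big(\Phi(m)+\omega(g^2-m^2)\big)\le\int\big(\Phi(m)+\omega(z^2-m^2)\big).
\]
Here $\Phi(m)$, $\omega m^2$ and $\omega z^2$ are bounded and are $O(s^{-1-1/c})$ at infinity. For $0\le\rho\le c+1$, the hypothesis and \eqref{eq:c} give
\[
|\psi(\rho m)-\psi(m)|\ge\psi(m)|\rho^{1/c}-1|\ge c^{-1}(c+1)^{1/c-1}\psi(m)|\rho-1|\ge c^{-2}\psi(m)|\rho-1| .
\]
Since $cf\le(c+1)m$ and $cf-m=c(m-z)$, we obtain
\[
\Phi(cf)\ge\Phi(m)+\psi(m)(cf-m)+\omega(z-m)^2
=\Phi(m)+\omega(z^2-m^2)+\psi(m)(cf-z).
\]
Finally, $cf-z=\frac{c+1}c\big(cm+(c+1)sm'\big)$ and $ct\psi(t)\ge(c+1)\Phi(t)$, so
\[
\int\psi(m)(cf-z)=\frac{c+1}c\int\big(cm\psi(m)-(c+1)\Phi(m)\big)\ge0.\qedhere
\]
\end{proof}

\begin{remark}
For $\Phi(t)=(1+\lambda t)^{p-2}t^2$ with $1<p\le2$ and $\lambda>0$, the quotient $t\Phi''/\Phi'$ lies in $[p-1,1]$. Korn's constant for this function is therefore at most $p^*-1$, against the bound $3(p^*-1)$ in~\cite{Cas}.
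\end{remark}

\section{Tangential boundary conditions}

Let $P$ be as in Theorem~\ref{thm:polytope}, and identify vector fields with $1$-forms. Let $\dd$ be the exterior derivative with its maximal domain in $L^2(P)$, and let $\delta$ be its Hilbert space adjoint. Let $W^k$ be the space of $k$-forms in $W^{1,2}(P)$ whose contraction with $n$ vanishes on $\partial P$. We use two known facts.
\begin{itemize}
\item On a bounded convex domain, the $k$-forms in $D(\dd)\cap D(\delta)$ are exactly those of $W^k$ (Mitrea~\cite{Mit}).
\item The self-adjoint operator associated with the form $\|\dd v\|^2+\|\delta v\|^2$ is $\dd\delta+\delta\dd$, with its natural domain. This holds in any Hilbert complex~\cite{BL}.
\end{itemize}
Since the facets are flat, Gaffney's identity has no boundary term (compare~\cite{BP,CDS}).

\begin{lemma}\label{lem:gaffney}
For $v,v'\in W^k$ we have $\langle\nabla v,\nabla v'\rangle=\langle\dd v,\dd v'\rangle+\langle\delta v,\delta v'\rangle$.
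\end{lemma}

\begin{proof}
Approximating $v'$ by $v'\min(1,R/|v'|)$, we may assume that it is bounded. The faces of codimension two have zero $W^{1,2}$-capacity, so after multiplying by logarithmic cut-offs we may assume that $v'$ vanishes near them. By a partition of unity, we may assume that $v'$ is supported in a ball $B$ such that $B\subset P$ or $B\cap P$ is a half-ball.

In the second case, extend $v$ and $v'$ to $B$ by pulling back under the reflection in the facet. The components that are extended oddly have zero trace, so the extensions lie in $W^{1,2}(B)$, and both sides of the identity double. For $v'$ compactly supported in $B$, the identity follows from $-\Delta=\dd\delta+\delta\dd$.
\end{proof}

For $1$-forms, $|\dd u|^2=2|\cA(u)|^2$ and $\delta u=-\dv u$. The lemma thus gives
\begin{equation}\label{eq:E0}
\langle\cE_0(\varphi),\cE_0(u)\rangle=\frac12\langle\dd\varphi,\dd u\rangle+\frac{d-1}{d}\langle\delta\varphi,\delta u\rangle,
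\qquad\varphi,u\in W^1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:polytope}]
Let $u\in W^1$. Set $F=\cE_0(u)$ and $G=(\gamma\,\delta u,\ \dd u/\sqrt2)$. We take $\gamma=0$, so that $|G|=|\cA(u)|$, or $\gamma=d^{-1/2}$, so that $|G|=|\cA_0(u)|$.

The normals to the facets span $\R^d$, so the only constants in $W=W^0\oplus W^2$ are $0$-forms. They are orthogonal to $G$ because $\int_P\dv u=0$. Apply Lemma~\ref{lem:obstacle} to $H=G$, and write $v=(v_0,v_2)$ and $w=(w_0,w_2)$. By \eqref{eq:EL} and Lemma~\ref{lem:gaffney}, $v$ lies in the domain of $\dd\delta+\delta\dd$, and
\[
w_0=\delta\dd v_0,\qquad w_2=\dd\delta v_2+\delta\dd v_2 .
\]
The term $\delta\dd v_2$ is orthogonal to all exact forms. Define
\[
\varphi=\sqrt2\,\delta v_2+\frac{\gamma d}{d-1}\,\dd v_0 .
\]
Then $\varphi\in D(\dd)\cap D(\delta)$, so $\varphi\in W^1$ by convexity of $P$. Moreover $\dd\varphi=\sqrt2\,\dd\delta v_2$ and $\delta\varphi=\frac{\gamma d}{d-1}w_0$.

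The field $S=\cE_0(\varphi)$ is a combination of second derivatives of $v$, so it vanishes outside $\Omega$. By \eqref{eq:E0},
\[
\langle S,F\rangle=\langle w,G\rangle,\qquad
\|S\|^2=\|\dd\delta v_2\|^2+\frac{\gamma^2d}{d-1}\|w_0\|^2\le\|w\|^2 .
\]
Thus \eqref{eq:S} holds, and the first half of the proof of Proposition~\ref{prop:M} gives $\int M_t(|F|,|G|)\ge0$ for all $t>0$. Lemma~\ref{lem:rearr}(a) and $|\cE_0(u)|\le|\cE(u)|$ yield \eqref{I} for both pairs. The $L^p$ bounds follow from Proposition~\ref{prop:orlicz}(a). They are sharp because, by scaling, the constant $p-1$ is already needed for fields compactly supported in $P$.

Now let $1<p<2$, and let $P$ be the regular $N$-gon inscribed in the unit circle, $N\ge4$. For each side, rotate the coordinates so that the side is $\{x_1=h,\ |x_2|\le\ell\}$, where $h=\cos(\pi/N)$ and $\ell=\sin(\pi/N)$. On $P$ consider the field
\[
\zeta(x)=x_2\Big(1-\frac{h-x_1}{\ell-|x_2|}\Big)_+e_1\quad\text{for }|x_2|<\ell,\qquad\zeta(x)=0\quad\text{otherwise}.
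\]
It is supported in the right isosceles triangle with that side as hypotenuse, where $|\nabla\zeta|\le C\ell/(\ell-|x_2|)$. Hence $\int_P|\nabla\zeta|^p\le C_p\ell^2$, because $p<2$.

Let $u$ be the sum of the rotation $(-x_2,x_1)$ and of these $N$ fields. Then $u\in W^{1,p}(P,\R^2)$ is tangent to $\partial P$. As $N\to\infty$, we have $\|\cE(u)\|_{L^p}^p\le C_pN\ell^2\to0$, while $\|\cA(u)\|_{L^p}^p\to2^{p/2}\pi$.
\end{proof}

\section{Concluding remarks}\label{sec:end}

\subsection{General spaces}
It is natural to ask whether Korn's constant equals the constant for zigzag martingales in every rearrangement-invariant space, and for every Young function. Theorem~\ref{thm:ri} and Remark~\ref{rem:modular} show this under $2$-convexity or $2$-concavity. We have neither proved nor disproved it in general. The hypothesis is used only to handle Step 4 of Proposition~\ref{prop:ladder}, where two values of $|\cE(u)|^2$ (or, in the second case, of $|\cA(u)|^2$) are partly averaged. Without it, Theorem~\ref{thm:main} still gives an upper bound that is independent of $d$.

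\subsection{Other domains}
Convexity enters the proof of Theorem~\ref{thm:polytope} only through Mitrea's regularity theorem, and flatness only through Lemma~\ref{lem:gaffney}. Flatness cannot simply be dropped, since a rotation is tangent to a disc. We do not know what happens on non-convex polytopes.

\end{document}
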